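# Growth webs on surfaces: bases, quantum traces and zero divisors of $SL_n$ skein algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Westbury's growth algorithm produces webs whose expansions are triangular with units on the diagonal. We use this idea to construct, for every $n$, an explicit integral basis of planar webs for the $SL_n$ skein algebra of a triangulated punctured surface. The basis is indexed by hives, and its multiplication is triangular. We then prove the Lê–Yu conjecture that the $SL_n$ quantum trace is injective for all surfaces with boundary, and for surfaces without boundary when $[n]_q!$ is invertible. With no hypothesis on $q$ we give counterexamples. Finally, we prove that the $SL_n$ skein algebra of a closed surface of genus at least two is a domain for generic $q$.

## 1. Introduction

Fix $n\ge2$. Put $A=\mathbb Z[t^{\pm1}]$, $q=t^{2n^2}$ and $K=\mathbb Q(t)$, and let $R$ be a commutative $A$-algebra. We write $\doteq$ for equality up to a unit of $A$, and $[c]=\{1,\dots,c\}$.

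Let $V$ be the vector representation of $U=U_q(\mathfrak{sl}_n)$, with exterior powers $\Lambda^k$. Let $\mathcal W$ be the integral web category [CKM, E]. Its objects are tensor products of the $\Lambda^k$ and their duals, and its morphisms are the intertwiners preserving the standard $A$-lattices. For a connected oriented surface $\Sigma$, the skein algebra $\mathrm{Sk}_A(\Sigma)$ is spanned by $\mathcal W$-coloured ribbon graphs in $\Sigma\times[0,1]$, modulo the relations that hold in a ball. Put $\mathrm{Sk}_R=R\otimes_A\mathrm{Sk}_A$.

Sikora's version $\mathcal S_R(\Sigma)$ uses only $V$-coloured strands and $n$-valent vertices [Si, LS]. The natural map $\mathcal S_R\to\mathrm{Sk}_R$ is an isomorphism when $R$ is a domain in which $[n]_q!$ is invertible [Po]. The two usual sign conventions for the ribbon structure give isomorphic algebras, via a spin structure [LS].

If $\Sigma$ has boundary, consisting of open intervals, then $\mathcal S_R(\Sigma)$ denotes the stated skein algebra [LS] and $\overline{\mathcal S}_R(\Sigma)$ its reduced quotient. Without boundary, $\overline{\mathcal S}_R=\mathcal S_R$. For triangulable $\Sigma$, Lê and Yu [LY] constructed the *quantum trace* $\overline{\mathrm{tr}}$ from $\overline{\mathcal S}_R(\Sigma)$ to the Fock–Goncharov quantum torus.

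We consider three problems.

1. Find a basis of planar webs for $n\ge4$, glued from triangles and indexed by tropical points. See the introduction of [CD].
2. Is $\overline{\mathrm{tr}}$ injective over every domain $R$? This is conjectured in [LY, §1.2].
3. Is the skein algebra a domain? This is conjectured in [LY, §1.7]. For closed surfaces it is recorded as open in [BFR], even for generic $q$.

### Previous results

For $n=2$ all three problems are solved [BW, CL, PS]. For $n=3$, Sikora and Westbury [SW] found a web basis. On triangulable surfaces its coordinates were found in [DS, FS], and Problems 2 and 3 were solved by Higgins, H. K. Kim and Lê–Yu (see [LY]).

For general $n$, the best results I know are these.

- Web bases are known for the disc [W, F, E] and the annulus [QR, CD]. Reduced algebras of polygons have theta bases [CHW].
- The map $\overline{\mathrm{tr}}$ is injective for polygons [LY] and, away from small roots of unity, for the unstated skein algebra of the annulus [CD].
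- Unreduced stated algebras of surfaces with nonempty boundary are free modules and domains. Without interior punctures they embed in a larger quantum torus [LS, LY].
- For generic $q$, skein algebras of punctured surfaces are finitely generated Noetherian domains [BFR].
- At $q=1$ over $\mathbb C$, related polyhedral parametrizations appear in [GS, Ma].

### New results

**Theorem A.** *Let $\Sigma$ be a punctured surface without boundary, with an ideal triangulation $\mathcal T$. Let $\mathcal H(\mathcal T)$ be the ordered monoid of hives defined in §4. There are explicit crossingless webs $W(h)$, $h\in\mathcal H(\mathcal T)$, which form an $A$-basis of $\mathrm{Sk}_A(\Sigma)$ and satisfy*
$$W(h)W(h')\doteq W(h+h')+\sum_{h''<h+h'}c_{h''}W(h''),\qquad c_{h''}\in A.\tag{1}$$
*Hence $\mathrm{Sk}_R(\Sigma)$ is a free $R$-module and a finitely generated algebra for every $R$. It is a domain if $R$ is, and Noetherian if $R$ is.*

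**Theorem B.** *Let $\Sigma$ be triangulable and let $R$ be a domain.*

*(a) If $\partial\Sigma\ne\emptyset$, then $\overline{\mathrm{tr}}$ is injective. In particular $\overline{\mathcal S}_R(\Sigma)$ is a domain.*

*(b) If $\partial\Sigma=\emptyset$, then $\overline{\mathrm{tr}}$ has the same kernel as $\mathcal S_R(\Sigma)\to\mathrm{Sk}_R(\Sigma)$. In particular it is injective when $[n]_q!$ is invertible.*

*(c) If $\partial\Sigma=\emptyset$, $n\ge4$ is even and $q^2=-1$ in $R$, then $\overline{\mathrm{tr}}$ is not injective.*

**Theorem C.** *Let $\Sigma$ be closed of genus $g\ge2$. Let $k$ be a field of characteristic zero in which $t$ is transcendental. Then $\mathrm{Sk}_k(\Sigma)$ is a domain.*

Theorems A and B rest on Westbury's growth algorithm [W], extended to exterior powers by Fontaine and Elias. The main new observation is Lemma 3. It converts Westbury's triangularity into triangularity for a degree that is additive when webs are *superposed*. Theorem C needs a separate argument, by specialization to roots of unity.

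Our basis depends on choices, and we claim neither positivity nor mapping class group invariance. We leave Problem 3 open for closed surfaces at other parameters, and for Sikora's version without boundary when $[n]_q!$ is not invertible. For the torus, see [GJV].

## 2. Growth webs

The results of this section are essentially in [W, F, E]. We prove them in the form we need.

We use Lusztig's coproduct. The module $\Lambda^k$ has basis $v_I$, for $I\subset[n]$ with $|I|=k$, and $v_I$ has weight $\varepsilon_I$. We identify $\Lambda^0$ and $\Lambda^n$ with the unit object.

The *merge* sends $v_I\otimes v_J$ to a unit times $v_{I\cup J}$ if $I\cap J=\emptyset$, and to zero otherwise. It identifies $(\Lambda^k)^*$ with $\Lambda^{n-k}$. The form making tensor bases orthonormal is contravariant, so transposes of morphisms are morphisms. The *split* is the transpose of the merge. A *rung* splits a strand off one tensor factor and merges it into an adjacent one.

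A *word* is an object $X=\Lambda^{k_1}\otimes\dots\otimes\Lambda^{k_m}$. Its *weight* is $\sum\omega_{k_s}$, and its highest vector is $v_X=\bigotimes v_{[k_s]}$, with coordinate functional $v_X^*$. Let $X(\lambda)$ be the word of weight $\lambda$ with $0<k_1\le\dots\le k_m<n$, and write $v_\lambda=v_{X(\lambda)}$. By braiding, every object is isomorphic to some $X(\lambda)$.

A morphism $X\to X'$ between words of equal weight is *neutral* if it sends $v_X$ to a unit times $v_{X'}$. Isomorphisms are neutral. So is the rung $\Lambda^a\otimes\Lambda^b\to\Lambda^b\otimes\Lambda^a$, which plays the role of Westbury's diamond. Using these rungs, fix a neutral planar web between any two words of equal weight.

**One step of growth.** Suppose that $\kappa$ and $\kappa+\varepsilon_I$ are dominant. Write $I$ as a union of maximal intervals $(a_1,b_1],\dots,(a_r,b_r]$ in increasing order. Then $\varepsilon_I=\sum(\omega_{b_j}-\omega_{a_j})$, where $\omega_0=\omega_n=0$, and $\kappa'=\kappa-\sum\omega_{a_j}$ is dominant.

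Start from $\Lambda^0\otimes\Lambda^{b_1}\otimes\dots\otimes\Lambda^{b_r}$ and apply, from left to right, the rungs
$$\Lambda^{|I\cap[a_j]|}\otimes\Lambda^{b_j}\longrightarrow\Lambda^{a_j}\otimes\Lambda^{|I\cap[b_j]|}.$$
The image of $v_{I\cap[a_j]}\otimes v_{[b_j]}$ has exactly one term with first factor $v_{[a_j]}$. It is a unit times $v_{[a_j]}\otimes v_{I\cap[b_j]}$. Tensor on the left with $X(\kappa')$ and reorder by neutral webs. This gives a planar web
$$X(\kappa+\varepsilon_I)\to X(\kappa)\otimes\Lambda^{|I|}$$
for which the coefficient of $v_\kappa\otimes v_I$ in the image of the highest vector is a unit.

Call $\mathbf I=(I_1,\dots,I_m)$ *$\lambda$-admissible* if every $\kappa_s=\lambda+\varepsilon_{I_1}+\dots+\varepsilon_{I_s}$ is dominant. Put $Y=\bigotimes\Lambda^{|I_s|}$. Composing the steps gives the *growth web*
$$L_{\lambda,\mathbf I}:X(\kappa_m)\to X(\lambda)\otimes Y.$$

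**Lemma 1.** *We have $(v_\lambda^*\otimes1)L_{\lambda,\mathbf I}(v_{\kappa_m})\doteq v_{\mathbf I}+\sum_{\mathbf J\ne\mathbf I}c_{\mathbf J}v_{\mathbf J}$ with $c_{\mathbf J}\in A$. Each $\mathbf J$ that occurs satisfies*
$$\sum_{r\le s}|J_r\cap[c]|\le\sum_{r\le s}|I_r\cap[c]|\quad\text{for all }s,c,\tag{2}$$
*with equality for $s=m$.*

*Proof.* Expand the web as a state sum. In a term contributing to $v_\lambda\otimes v_{\mathbf J}$, the intermediate vector in $X(\kappa_s)$ has weight $\lambda+\sum_{r\le s}\varepsilon_{J_r}$. This is at most $\kappa_s$ in dominance order, which is (2). If $\mathbf J=\mathbf I$, all intermediate vectors are highest. So there is one term, and it is a product of units. ∎

Take $\lambda=0$ and fix $Y$ and $\kappa_m=\kappa$. By Pieri's rule, the number of admissible sequences is the dimension of the space of singular vectors of weight $\kappa$ in $Y$. By Lemma 1, the vectors $L_{0,\mathbf I}(v_\kappa)$ are therefore an $A$-basis of the integral singular vectors of that weight.

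**Lemma 2.** *A morphism $f:X\to Y$ of words with $f(v_X)=0$ is a sum of morphisms factoring through words of weight strictly below that of $X$.*

*Proof.* Let $\kappa$ be a maximal weight of the image of $f$. It is strictly below the weight of $X$, and $f(X_\kappa)$ consists of singular vectors. So on the weight space $X_\kappa$,
$$f=\sum_{\mathbf I}(x_{\mathbf I},-)\,L_{0,\mathbf I}(v_\kappa)$$
with integral $x_{\mathbf I}\in X_\kappa$. By maximality $f$ kills each $F_iX_{\kappa+\alpha_i}$, so $x_{\mathbf I}$ is singular. Write $x_{\mathbf I}=\sum c_{\mathbf{IJ}}L_{0,\mathbf J}(v_\kappa)$.

The morphism $\sum c_{\mathbf{IJ}}L_{0,\mathbf I}L_{0,\mathbf J}^{\mathsf T}$ agrees with $f$ on $X_\kappa$, and its terms factor through $X(\kappa)$. Subtracting it removes $\kappa$ from the weights of the image and introduces only lower weights. Repeat. The process stops because $X$ has finitely many weights. ∎

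In particular, two neutral morphisms $X\to X'$ agree up to a unit, modulo morphisms factoring through lower words.

## 3. The triangle

A *hive* is a pair $h=(\lambda,T)$ of the following kind:

- $\lambda$ is a dominant weight;
- $T$ is a semistandard tableau with entries in $[n]$ and at most $n-1$ rows;
- the sequence $\mathbf I$ of columns of $T$, read from right to left, is $\lambda$-admissible.

Its *type* is $(\lambda,\mu,\nu)$, where $\mu$ is the shape of $T$ and $\nu=\lambda+\operatorname{wt}T$. By the Littlewood–Richardson rule [St], the number of hives of this type is $\dim\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$.

Let $a_{ij}$ count the entries $j$ in row $i$. The conditions on $(\lambda,a)$ are dominance of $\lambda$, nonnegativity of $a$, and
$$\sum_{j\le c+1}a_{i+1,j}\le\sum_{j\le c}a_{ij},\qquad \lambda_{j+1}+\sum_{i\le r}a_{i,j+1}\le\lambda_j+\sum_{i<r}a_{ij}.$$
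The second family is admissibility, as one sees by cancelling entries $j,j+1$ that share a column. Thus hives form the monoid $\mathcal H$ of lattice points of a rational polyhedral cone in $\mathbb R^N$, where $N=\binom{n+2}2-3$. Partial sums convert these coordinates into those of Knutson and Tao [KT].

Define two additive functions,
$$|h|=\langle\lambda+\mu+\nu,2\rho\rangle,\qquad d(h)=d(a)=\sum(n-i)(n-j)a_{ij},$$
and the planar web
$$w(h)=L_{\lambda,\mathbf I}:X(\nu)\to X(\lambda)\otimes X(\mu).$$

**Symbols.** The quantum matrix algebra $O_q(M_n)$ has an $A$-basis of ordered monomials $x^a$. Its generators commute up to units, with one exception: for $i<k$ and $j<l$, the commutator of $x_{ij}$ and $x_{kl}$ is a multiple of $x_{il}x_{kj}$. This correction lowers $d$ by $(k-i)(l-j)$. Hence
$$x^ax^b\doteq x^{a+b}+(\text{monomials of smaller }d).\tag{3}$$
Each homogeneous component of $O_q(M_n)$ embeds in $U^*$ by matrix coefficients.

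For a morphism of words $f:Z\to X\otimes Y$, define
$$y_f=(v_X^*\otimes1)f(v_Z),\qquad \sigma(f)(u)=v_Y^*(u\,y_f)\quad(u\in U).$$
Thus $\sigma(f)\in O_q(M_n)$ is obtained from $y_f$ by replacing each $v_{\mathbf J}$ by the product of the quantum minors with rows $[|J_s|]$ and columns $J_s$. Neutral morphisms on the three sides change $\sigma(f)$ only by a unit.

**Lemma 3.** *For a hive $h=(\lambda,a)$, we have $\sigma(w(h))\doteq x^a+(\text{monomials of smaller }d)$.*

*Proof.* The diagonal term of a minor is its unique term of largest $d$. By (3), the product of minors attached to $\mathbf J$ has a unique monomial of largest $d$, with unit coefficient. For $\mathbf J=\mathbf I$ this monomial is $x^a$. In general its degree is
$$D(\mathbf J)=\sum_{c=1}^{n-1}\sum_s\varphi(|J_s\cap[c]|),\qquad\varphi(b)=\sum_{i=1}^b(n-i)=(n-\tfrac12)b-\tfrac12b^2.$$

Suppose $\mathbf J$ occurs in Lemma 1. Fix $c$, and put $b_s=|I_s\cap[c]|$ and $b'_s=|J_s\cap[c]|$. The entries $\le c$ of $T$ form a Young diagram, so $b_1\le\dots\le b_m$. By (2), the sums $P_s=\sum_{r\le s}(b'_r-b_r)$ satisfy $P_s\le0$ and $P_m=0$. Summation by parts gives
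$$\sum_s b_s'^2-\sum_s b_s^2=\sum_s(b'_s-b_s)^2+2\sum_{s<m}(b_s-b_{s+1})P_s\ge\sum_s(b'_s-b_s)^2.$$
Also $\sum b'_s=\sum b_s$. Summing over $c$ gives $D(\mathbf J)<D(\mathbf I)$ unless $\mathbf J=\mathbf I$. ∎

Let $\mathrm{Low}\subset\operatorname{Hom}_{\mathcal W}(Z,X\otimes Y)$ be the span of the morphisms that factor, on one of the three sides, through a word of lower weight. Over $K$, let $\bar f\in\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$ be the component of $f$ on the highest summands of the three words.

**Proposition 4.** *The $\overline{w(h)}$ of type $(\lambda,\mu,\nu)$ are linearly independent, and*
$$\operatorname{Hom}_{\mathcal W}(X(\nu),X(\lambda)\otimes X(\mu))=\bigoplus_hA\,w(h)\oplus\mathrm{Low}.$$

*Proof.* The symbol $\sigma(f)$ depends only on $\bar f$. By Lemma 3 the $\overline{w(h)}$ are independent, so by counting they are a $K$-basis. Suppose $\bar f=\sum c_h\overline{w(h)}$. Then $\sum c_h\sigma(w(h))=\sigma(f)$ is integral, and Lemma 3 forces $c_h\in A$. Elements of $\mathrm{Low}$ have $\bar f=0$, so it remains to prove the converse.

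We use three facts about Lusztig's based modules [Lu, §§27.1–27.3].

- A word has a canonical $A$-basis, and its highest summand is spanned by part of that basis.
- A tensor product of based modules has a canonical $A$-basis $b\diamond b'$. For submodules spanned by basis elements, their tensor product is spanned by the corresponding $b\diamond b'$.
- The invariant functionals on a based module are spanned by a subset of the dual basis.

Regard $f$ as an invariant functional on $M_1\otimes M_2\otimes M_3$, where the $M_j$ are words, with highest summands $N_j$. Write $f=\sum c_bb^*$, with each $b^*$ invariant and $c_b\in A$.

If $\bar f=0$, then $f$ vanishes on $N_1\otimes N_2\otimes N_3$. So each $b=b_1\diamond b_2\diamond b_3$ that occurs has $b_j\notin N_j$ for some $j$. Then $b^*$ vanishes when its $j$th argument lies in $N_j$. Viewed as a morphism out of $M_j$, it kills the highest vector. By Lemma 2 it lies in $\mathrm{Low}$. ∎

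**Proposition 5.** *Superpose $w(h)$ and $w(h')$ in a triangle. Up to isomorphisms on the three sides and a unit, the result is*
$$w(h+h')+\sum c_{h''}w(h'')\pmod{\mathrm{Low}},$$
*where each $h''$ has the type of $h+h'$ and $d(h'')<d(h+h')$.*

*Proof.* For $f:Z\to X\otimes Y$ and $f':Z'\to X'\otimes Y'$, put
$$f\star f'=(1\otimes\beta\otimes1)(f\otimes f'),$$
where $\beta:Y\otimes X'\to X'\otimes Y$ is a crossing. On weight vectors, a crossing is a unit times the flip, plus correction terms. For one of the two crossings, all corrections lower the weight in $X'$. Choose that one.

The functional $v_{X'}^*$ kills the corrections. Hence $y_{f\star f'}\doteq y_f\otimes y_{f'}$, and
$$\sigma(f\star f')\doteq\sigma(f)\sigma(f').$$
The superposition of $f$ over $f'$ is either $f\star f'$ or $f'\star f$, up to braids on the sides. In both cases Lemma 3, formula (3) and Proposition 4 give the claim. ∎

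## 4. Proof of Theorem A

Choose a bottom side in each triangle of $\mathcal T$. A hive of type $(\lambda,\mu,\nu)$ then assigns outgoing weights $\lambda,\mu,\nu^*$ to the three sides. Let $\mathcal H(\mathcal T)$ consist of the families $h=(h_\tau)$ of hives that assign dual weights to the two sides of each interior edge. By Gordan's lemma this monoid is finitely generated.

Put $|h|=\sum|h_\tau|$ and $d(h)=\sum d(h_\tau)$. Order hives first by $|h|$, then by $d(h)$, then lexicographically. This order is compatible with addition. It is a well-order, because there are finitely many hives with a given value of $|h|$.

To define $W(h)$, place $w(h_\tau)$ in each triangle. Across each edge, identify $(\Lambda^k)^*$ with $\Lambda^{n-k}$ and join the two words by the fixed neutral planar web.

**Spanning.** A diagram transverse to $\mathcal T$ has a weight on each side of each triangle. Define its *size* by the same formula as $|h|$. We show by induction that diagrams of size at most $m$ lie in the span of the $W(h)$ with $|h|\le m$.

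Insert isomorphisms and their inverses so that every triangle has standard words on its sides and every edge carries an isomorphism. By Lemma 2, replace each edge isomorphism by a unit times the chosen neutral web. By Proposition 4, replace each triangle morphism by a combination of the $w(h_\tau)$. Each error term factors through a lower word beside some edge. Sliding that word onto the edge decreases the size, so induction applies.

**Independence.** Over $K$ the representation category is semisimple. Decomposing the object on each edge into simple summands gives the spin network decomposition
$$\mathrm{Sk}_K(\Sigma)\cong\bigoplus_{\text{edge weights}}\ \bigotimes_\tau\operatorname{Hom}(V_{\nu_\tau},V_{\lambda_\tau}\otimes V_{\mu_\tau}).$$
This is the semisimple case of excision; see [Ki, Co]. The web $W(h)$ has components only at edge weights that are at most those of $h$. At the weights of $h$, its component is a nonzero multiple of $\bigotimes_\tau\overline{w(h_\tau)}$. These tensors are independent by Proposition 4. Considering the hives of largest size in a linear relation proves independence.

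**Products.** Superpose $W(h)$ and $W(h')$. On each edge we obtain a tensor product of neutral morphisms composed with braids, which is again neutral. Apply Proposition 5 in each triangle and then the spanning argument. We get a unit times $W(h+h')$, terms of the same size and smaller $d$, and terms of smaller size. This is (1).

By (1), the associated graded algebra of $\mathrm{Sk}_R(\Sigma)$ is the monoid algebra of $\mathcal H(\mathcal T)$, twisted by units. It is a quotient of a quantum affine space on finitely many generators, and it is a domain if $R$ is. The remaining assertions lift from it by induction along the well-order. ∎

## 5. Proof of Theorem B

### 5.1 Stated webs

Endpoints of stated webs carry states $i\in[n]$. Give the state $i$ *degree* $n+1-2i$. We use the following facts from [LS] and [LY].

**(S1)** The endpoints on a boundary edge, ordered by height, form an object $Y$. Their states form a weight basis of $Y$, or of its dual for the opposite ordering convention. Degree is the pairing of the weight with $2\rho$, up to a fixed sign. A web in a collar of the edge may be erased by applying its Reshetikhin–Turaev matrix to the states. Total degree grades $\mathcal S$ and $\overline{\mathcal S}$.

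**(S2)** The splitting map $\Theta$ cuts along the interior edges of $\mathcal T$ and sums over equal states on the two sides of each cut. We have $\overline{\mathrm{tr}}=(\bigotimes_\tau\overline{\mathrm{tr}}_\tau)\circ\Theta$. For a triangle $\tau$, the map $\overline{\mathrm{tr}}_\tau$ is injective, and $\overline{\mathcal S}(\tau)$ contains a quantum affine space on $N$ generators [LY, §1.5].

**(S3)** At each boundary puncture there are corner arcs $C_{ij}$, of both orientations, with state $i$ at the *first* end and $j$ at the *second*. Every boundary edge receives the second ends from one of its two corners. The reduced algebra is the quotient by the *bad arcs*, those with $i<j$. Exchanging the height of a corner end with that of an endpoint farther along the edge multiplies a web by a unit, and adds terms with smaller $i$ or larger $j$. In $\overline{\mathcal S}$, the $C_{ii}$ are invertible and commute up to units with every stated web [LY, §7].

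**(S4)** If $\partial\Sigma\neq\emptyset$, then $\mathcal S_A(\Sigma)$ is $A$-free.

Suppose $\partial\Sigma\ne\emptyset$. A $\mathcal W$-diagram with integral states defines an element of $\mathcal S_K(\Sigma)$, by [Po] and because $\Lambda^k$ is a summand of $V^{\otimes k}$ over $K$. This element lies in $\mathcal S_A(\Sigma)$. Indeed, put an identity coupon on each closed loop, slide all coupons to the boundary, and erase them by (S1). Only coloured arcs remain. A stated $\Lambda^k$-arc is a quantum minor, hence an integral combination of stated $V$-cables.

So stated $\mathcal W$-diagrams, and the relations among them, make sense over every $R$. Applying this to triangles shows that, when $\partial\Sigma=\emptyset$, the map $\Theta$ factors through $\mathrm{Sk}_R(\Sigma)$.

An object of weight $\lambda$ has a unique state of largest degree $\langle\lambda,2\rho\rangle$, its *top state*. Let $T(\Sigma)\subset\overline{\mathcal S}_R(\Sigma)$ be the subalgebra spanned by diagrams with the top state on every boundary edge.

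By (S1), such a diagram vanishes if it factors through a lower word at a boundary edge, and isomorphisms in a collar change it by units. Define $W(h)$ as in §4, with top states and no condition on the boundary weights. The spanning and product arguments of §4 now apply unchanged. Thus the $W(h)$ span $T(\Sigma)$ and satisfy (1).

### 5.2 Growth removes states

The next lemma is an analogue, for all $n$, of the low-rank comparisons with Muller's skein algebra; see [LY, §1.4] and [IY].

**Lemma 6.** *Given finitely many stated webs $x$, there is a monomial $\Delta$ in the arcs $C_{ii}$ such that $x\Delta\in T(\Sigma)$ for all of them.*

*Proof.* Fix a boundary edge $e$ and the corner whose second ends lie on $e$. Let $C(y)$ be the corner cable coloured $X(\lambda)$, with the top state at its first end and the basis state $y$ at its second. We claim that $C(y)=0$ unless $y$ is top, and that $\Delta_e=C(\mathrm{top})$ is a unit times a monomial in the $C_{ii}$.

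Expand the cable into $V$-cables. If $y$ is not top, the first ends have larger total degree than the second ends. If both groups of ends lie on $e$, we must also exchange their heights to obtain products of single arcs. By (S3), the correction terms strictly increase the difference in degree. A product with positive difference contains a bad arc, so it vanishes. If $y$ is top, what remains is a product of principal minors. Every nondiagonal term of such a minor contains a bad arc. This proves the claim.

Let $D(z)$ be a diagram with word $Y$ and state $z\in Y$ at $e$. Stack the cable above or below it so that the adjacent endpoints at $e$ form $X(\lambda)\otimes Y$. Attach the growth web $L_{\lambda,\mathbf I}$ in the collar, with the top state on $X(\kappa_m)$. By (S1) and the claim, this diagram equals, up to a unit,
$$D\big((v_\lambda^*\otimes1)L_{\lambda,\mathbf I}(v_{\kappa_m})\big)\,\Delta_e.$$
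Here top states are written as highest vectors. Under the opposite sign convention, replace every $i$ by $n+1-i$ in Lemma 1; its proof is unchanged.

For sufficiently dominant $\lambda$, every sequence $\mathbf I$ indexing the basis of $Y$ is admissible. By Lemma 1, the displayed vectors then form an $A$-basis of $Y$. So each $D(z)\Delta_e$ is a combination of diagrams with top state at $e$. Top states on other edges remain top.

Treat the edges in turn. Each $\Delta_e$ lies in $T(\Sigma)$ and commutes with stated webs up to units, so a product of them works for all the given webs. ∎

**Lemma 7.** *Over any field, the top-stated webs $w(h)$, $h\in\mathcal H$, are linearly independent in $\overline{\mathcal S}(\tau)$.*

*Proof.* Let $T_m$ be the span of those with $|h|\le m$. Let $E$ be the span of a finite set of stated webs, chosen so that $E$ contains $1$ and the $N$ generators in (S2). By Lemma 6, $E\Delta\subset T_C$ for some $\Delta$ and $C$. Since $\Delta E=E\Delta$, we get $E^m\Delta^m\subset T_{Cm}$. As $\Delta$ is invertible,
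$$\dim T_{Cm}\ge\binom{m+N}{N}.$$

Suppose there is a linear relation, with largest hive $h_0$. Multiply it by $w(h)$ and use (1). This expresses $w(h_0+h)$ through smaller hives. So $T_m$ is spanned by the $w(h)$ with $|h|\le m$ and $h\notin h_0+\mathcal H$.

For each such $h$, one of the linear forms defining the cone takes a nonnegative integer value smaller than its value at $h_0$. These hives therefore lie in finitely many affine hyperplanes of $\mathbb R^N$, and their coordinates are $O(m)$. Hence $\dim T_m=O(m^{N-1})$, a contradiction. ∎

### 5.3 Parts (a) and (b)

Let $x=\sum c_hW(h)$, with coefficients in $R$ not all zero, and let $m$ be the largest size that occurs. In the state sum for $\Theta(W(h))$, the largest total degree is $|h|$. It is attained only by top states. So the degree $m$ component of $\Theta(x)$ is
$$\sum_{|h|=m}(\text{unit})\,c_h\bigotimes_\tau w(h_\tau).$$
By Lemma 7 this is nonzero over the fraction field of $R$. By (S2), $x$ has nonzero quantum trace.

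If $\partial\Sigma=\emptyset$, the $W(h)$ span $\mathrm{Sk}_R(\Sigma)$, which proves (b).

If $\partial\Sigma\ne\emptyset$, we have shown that $\overline{\mathrm{tr}}$ is injective on $T(\Sigma)$. Suppose $\overline{\mathrm{tr}}(x)=0$. Lemma 6 gives an invertible $\Delta$ with $x\Delta\in T(\Sigma)$. Then $x\Delta=0$, so $x=0$. This proves (a). ∎

### 5.4 Part (c)

Let $\gamma$ be an embedded cycle in the dual graph of $\mathcal T$. The composite $V^{\otimes2}\to\Lambda^2\to V^{\otimes2}$ is an $A$-combination of the identity and a crossing. Let $x\in\mathcal S_A(\Sigma)$ be the closure of this combination along $\gamma$. Its image in $\mathrm{Sk}_A$ is a unit times $[2]_q$ times the $\Lambda^2$-coloured curve $\gamma$. So $\overline{\mathrm{tr}}(x)=0$ over $R$.

It remains to show that $x\neq0$ in $\mathcal S_R(\Sigma)$. The module $\mathcal S_A(\Sigma)$ is graded by $H_1(\Sigma;\mathbb Z/n)$, and $x$ lies in degree $2[\gamma]\ne0$. All webs of this degree are nonempty.

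Embed $\Sigma\times[0,1]$ in $\mathbb R^3$ with $\gamma$ unknotted, and let $\mathrm{ev}$ be the Reshetikhin–Turaev evaluation. A nonempty web is the closure of an integral scalar endomorphism of $V$, so its evaluation is divisible by $[n]_q$. Hence $\mathrm{ev}/[n]_q$ is an $A$-valued linear functional on the summand of degree $2[\gamma]$, and it specializes to $R$. Its value on $x$ is, up to a unit,
$$[2]_q\binom n2_q\Big/[n]_q=[n-1]_q.$$
This is $\pm1$ when $n$ is even and $q^2=-1$. ∎

## 6. Proof of Theorem C

Put $G=SL_n$ and $\delta=n^2-1$. Let $\mathcal Y\subset G^{2g}$ be the scheme-theoretic fibre over $1$ of the product of commutators.

In characteristic zero, $\mathcal Y$ is geometrically irreducible of codimension $\delta$ [RBC]. It is thus a local complete intersection. It is smooth at irreducible representations, so it is reduced. By spreading out, $\mathcal Y$ is also geometrically integral of codimension $\delta$ in all large characteristics.

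### 6.1 Quantum Hamiltonian reduction

Let $O=O_q(SL_n)$ over $A$. Remove a disc from $\Sigma$, and let $\mathcal L$ be the stated skein algebra, or quantum graph algebra, of the resulting surface with one boundary edge. Let $B$ be the analogous algebra of the annulus, with counit $\epsilon$. We use the following known descriptions.

**(Q1)** As a module, $\mathcal L=O^{\otimes2g}$. Each factor has two commuting $U$-actions, called *legs*, and the $4g$ legs are linearly ordered. The product is $x*y=\mathrm{mult}(J(x\otimes y))$. Here $\mathrm{mult}$ is the ordinary product, and $J$ is a product of $R$-matrices, one on leg $a$ of $x$ and leg $b$ of $y$ for each $a>b$. The algebra $B$ is obtained in the same way from one copy of $O$ [LS, BBJ].

**(Q2)** Holonomy along the boundary gives the quantum moment map $\Phi:B\to\mathcal L$. It is expressed by braidings and duality maps, so it is defined over $A$. At $t=1$ it is pullback along the product of commutators. Put
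$$M=\mathcal L/\mathcal L\,\Phi(\ker\epsilon).$$
Then $\mathrm{Sk}_k(\Sigma)\cong M_k^U$, with the product induced from $\mathcal L$ [BBJ; BFR, §1.2]. Right multiplication therefore embeds $\mathrm{Sk}_k(\Sigma)$ in $\operatorname{End}_{\mathcal L_k}(M_k)^{\mathrm{op}}$.

**(Q3)** Let $t$ be a primitive $p$th root of unity, with $p\nmid2n$ prime. The $x_{ij}^p$ generate a central copy of the classical coordinate ring of $G$ in $O$. The module $O$ is finite over it, and is projective over it when the ground ring is a field of characteristic zero [PW, DL].

Frobenius pullbacks of classical representations have trivial braiding with every representation; here we use that $q^{1/n}$ is itself a $p$th root of unity. So $J$ acts trivially when one argument lies in the Frobenius subalgebra. Consequently $\mathcal L$ contains a central copy $Z$ of the coordinate ring of $G^{2g}$, and $\mathcal L=O^{\otimes2g}$ as a $Z$-module. The same holds for $B$. On these subalgebras the formula for $\Phi$ becomes the classical one, so $\Phi$ restricts to pullback along the product of commutators. Compare [GJS, BFR2].

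By (Q2), it suffices to prove that every nonzero endomorphism of $M_k$ is injective.

**Lemma 8.** *(i) The module $M[1/f]$ is free over $A[1/f]$ for some $f\ne0$.*

*(ii) Over any field $F$ of characteristic zero, $B_F$ is Noetherian of global dimension at most $\delta$.*

*Proof.* Since $J$ is invertible, the matrix entries generate $\mathcal L$. Give the entry $x_{ij}$ with legs $a,b$ the weight
$$C_2\pm C_1(ai+bj)+ij,\qquad C_2\gg C_1\gg0.$$
An $R$-matrix correction raises the state on one leg and lowers it equally on another, in a direction fixed by their order. Choose the sign so that this lowers the total weight. The corrections in the relations of $O_q(M_n)$ preserve the sum of the terms $ai+bj$ and lower the sum of the terms $ij$. Thus generators commute up to units, modulo quadratic terms of lower weight.

(i) The ordered $*$-monomials $x^\alpha$ span $\mathcal L$. Order them by weight and then lexicographically. Let $\mathfrak a_\alpha\subset A$ be the ideal of those $c$ for which $cx^\alpha\in M$ is a combination of smaller monomials. Then $\mathfrak a_\alpha\subset\mathfrak a_{\alpha+\beta}$. By Dickson's lemma, some $f\ne0$ lies in all the nonzero $\mathfrak a_\alpha$. The monomials with $\mathfrak a_\alpha=0$ are a basis of $M[1/f]$.

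(ii) Twist $O_q(M_n)$ as in (Q1) to obtain a graded $F$-algebra $\tilde B$. Its ordered monomials span, and by counting dimensions they are a basis. Its associated graded algebra for the weight filtration is thus a quantum affine space on $n^2$ generators. So $\tilde B$ is Noetherian of global dimension at most $n^2$ [MR, Ch. 7].

The quantum determinant $D$ is invariant on both legs. So it is central in $\tilde B$, and $B_F=\tilde B/(D-1)$. The grading gives
$$B_F[z^{\pm1}]\cong\tilde B[D^{-1}][z]/(z^n-D).$$
Central localization and a free separable extension do not increase global dimension. The left side has global dimension $\operatorname{gldim}B_F+1$, which proves (ii). ∎

### 6.2 Roots of unity

Let $p$ be a large prime, and let $F$ be a number field in which $t$ is a primitive $p$th root of unity. Let $\mathfrak o\subset F$ be a discrete valuation ring above $p$, with uniformizer $\pi$ and residue field $\mathbb F$. Note that $t=1$ in $\mathbb F$.

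**Lemma 9.** *The module $M_F$ is torsion-free over the domain $F[\mathcal Y]$.*

*Proof.* By Lemma 8, the $B_F$-module $\epsilon$ has a resolution $P_\bullet$ by finitely generated projectives, of length at most $\delta$. By (Q3), $\mathcal L_F\otimes_{B_F}P_\bullet$ is a complex of finitely generated projective modules over the regular ring $Z_F$. Its zeroth homology is $M_F$.

Central elements of $\ker\epsilon$ act null-homotopically on $P_\bullet$. So all the homology is killed by the ideal of $\mathcal Y$, which has height $\delta$. By the Peskine–Szpiro acyclicity lemma, the complex resolves $M_F$. Thus $\operatorname{pd}_{Z_F}M_F\le\delta$.

By the Auslander–Buchsbaum formula, every associated prime of $M_F$ has height at most $\delta$. It must therefore be the ideal of $\mathcal Y$. ∎

**Lemma 10.** *We have $M_{\mathfrak o}\subset M_F$, $M_{\mathfrak o}/\pi M_{\mathfrak o}=\mathbb F[\mathcal Y]$, and $\bigcap_i\pi^iM_{\mathfrak o}=0$.*

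*Proof.* The middle statement follows from (Q2).

Take a free resolution $Q_\bullet$ of $\epsilon$ over $B_{\mathfrak o}$. It remains a resolution modulo $\pi$. The complex $\mathcal L_{\mathfrak o}\otimes_{B_{\mathfrak o}}Q_\bullet$ is $\mathfrak o$-flat. Its long exact sequence for multiplication by $\pi$ shows that the kernel of $\pi$ on $M_{\mathfrak o}$ is a quotient of
$$\operatorname{Tor}_1^{\mathbb F[G]}(\mathbb F[G^{2g}],\mathbb F).$$
Since $\mathcal Y_{\mathbb F}$ has codimension $\delta$, local parameters at $1\in G$ pull back to a regular sequence. So this group vanishes, and $M_{\mathfrak o}\subset M_F$.

The module $M_{\mathfrak o}$ is finite over the Noetherian ring $Z_{\mathfrak o}$. By Krull's theorem, $\bigcap\pi^iM_{\mathfrak o}$ is killed by some $1-\pi z$ with $z\in Z_{\mathfrak o}$. This element acts as the identity on $\mathbb F[\mathcal Y]\ne0$. It therefore acts nontrivially on $M_F$, and is nonzero in $F[\mathcal Y]$. By Lemma 9 the intersection is zero. ∎

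### 6.3 Conclusion

Suppose $\psi(m)=0$, where $\psi$ is a nonzero endomorphism of $M_k$ and $0\ne m\in M_k$. Since $M$ is cyclic, $\psi(1)\ne0$. Since $M$ is finitely presented, these data are defined over a finitely generated $A$-subalgebra $A'\subset k$. Enlarge $A'$ to invert $f$ and one nonzero coordinate of each of $m$ and $\psi(1)$ in the basis of Lemma 8.

As $t$ is transcendental, the image of $\operatorname{Spec}(A'\otimes\mathbb Q)$ in the $t$-line is cofinite. So for a large prime $p$ there is a homomorphism $A'\to F$, with $F$ as in §6.2. After specializing, we still have $m\ne0$, $\psi(1)\ne0$ and $\psi(m)=0$ in $M_F$.

By Lemma 10, we may rescale $m$ and $\psi$ by powers of $\pi$ so that both $m$ and $\psi(1)$ lie in $M_{\mathfrak o}\setminus\pi M_{\mathfrak o}$. Then $\psi$ preserves $M_{\mathfrak o}$. Modulo $\pi$, it is multiplication by a nonzero element of the commutative domain $\mathbb F[\mathcal Y]$. Hence $\psi(m)\ne0$, a contradiction. ∎
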